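\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\ii}{\mathrm i}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\be}{\mathbf e}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ad}{ad}

\title[Almost periodic solutions in arbitrary dimension]{Almost periodic solutions for Hamiltonian PDEs with unbounded perturbations in arbitrary space dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
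We consider Hamiltonian equations
$$\ii\partial_tu=\lambda(D)u+V*u+\partial_{\bar u}P(u)$$
on $\T^d$, $d\ge1$, whose nonlinearity loses $q>0$ derivatives. Under a gap condition on $\lambda$, we prove that for almost every convolution potential $V$ there are full dimensional invariant tori filled with almost periodic solutions. For $d\ge2$ and $\lambda(D)=|D+\alpha|^p$ with typical $\alpha$, the condition holds whenever $q<p-2$. The order $p-2$ is critical: above it, we exhibit cubic equations that have no torus of this kind for any bounded potential.
\end{abstract}
\maketitle

\section{Introduction}

A linear dispersive equation on a torus is a family of uncoupled oscillators, and a typical solution excites all of them. For nonresonant frequencies it fills a torus with one angle for each Fourier mode. KAM theory asks whether such full dimensional tori are still present once a nonlinear term is added. Two features make the question hard: derivatives in the nonlinearity, and a space dimension larger than one. This paper treats them together.

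\begin{defn}
A function $u:\R\to H^s$ is \emph{quasi-periodic} if $u(t)=U(\omega t)$ with $U$ continuous on a finite dimensional torus. It is \emph{almost periodic} if it is a uniform limit of quasi-periodic functions.
\end{defn}

\subsection{Context and background}
Let $p$ and $q$ be the orders of the linear and nonlinear parts of a Hamiltonian PDE on $\T^d$. For finite dimensional tori the picture is as follows.

\begin{description}
\item[Case 1 ($q\le0$)] Quasi-periodic solutions are known in every dimension; see for instance \cite{Bou98,EK10,BB13}.
\item[Case 2 ($q>0$, $d=1$)] Consecutive eigenvalues differ by about $n^{p-1}$, so the critical order is $p-1$. The range $q<p-1$ rests on Kuksin's lemma \cite{Kuk97}, and $q=p-1$ is due to Liu and Yuan \cite{LY10,LY11}. Pseudo-differential methods go further \cite{BBM16}.
\item[Case 3 ($q>0$, $d\ge2$)] Much less is known. The results include periodic solutions \cite{XYY26,YY25}, quasi-periodic solutions of traveling wave type \cite{YY26}, forced Euler flows \cite{BM21}, and reducibility of some linear equations, as in \cite{FG19}.
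\end{description}

Wu and Yuan \cite{WY26a} constructed full dimensional tori for the derivative nonlinear Schr\"odinger (DNLS) equation
\begin{equation}\label{dnls}
\ii\partial_tu+\Delta u-V*u+\ii|u|^2\partial_{x_1}u=0
\end{equation}
on the circle, and pointed to higher dimensions as open. We construct full dimensional tori in Case 3, and we find the critical order there. It is $p-2$, not $p-1$.

\subsection{Statement of the main result}
We study
\begin{equation}\label{eq}
\ii\partial_tu=\lambda(D)u+V*u+\partial_{\bar u}P(u),\qquad u=\sum_{n\in\Z^d}u_ne^{\ii n\cdot x},\quad x\in\T^d=(\R/2\pi\Z)^d .
\end{equation}
Here $D=-\ii\nabla$. The operators $\lambda(D)$ and $V*$ multiply $u_n$ by real numbers $\lambda_n$ and $V_n$, and the last term has Fourier coefficients $\partial P/\partial\bar u_n$. Put $\jb n=\max\{1,|n|\}$ and fix any $\kappa\ge0$. The potential ranges over
$$\mathcal Q=\prod_{n\in\Z^d}[0,\jb n^{-\kappa}],$$
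which carries the product $\mathbb P$ of the normalized Lebesgue measures.

For $a=(n,\sigma)\in\mathcal Z:=\Z^d\times\{\pm1\}$ write $\sigma_a=\sigma$, $\bar a=(n,-\sigma)$, $\iota(a)=\sigma n$ and $\jb a=\jb n$. Set $u_{(n,+)}=u_n$ and $u_{(n,-)}=\bar u_n$. We make two assumptions, with the same $q>0$.

\begin{description}
\item[(H1)] $P$ is a finite sum of forms $\sum P_{a_1\dots a_r}u_{a_1}\cdots u_{a_r}$ of degrees $r\ge3$. The coefficients are real and symmetric, satisfy $P_{\bar a_1\dots\bar a_r}=P_{a_1\dots a_r}$, and vanish unless $\sum_i\iota(a_i)=0$. Moreover $|P_{a_1\dots a_r}|\le C\mu_1^q\mu_3^C$, where $\mu_1\ge\mu_2\ge\cdots$ are the numbers $\jb{a_i}$.
\item[(H2)] There are $c,C>0$ and $0<\delta<1$ such that, for all large $|n|$, we have $c\jb n^q\le\lambda_n\le C\jb n^C$ and
$$|\lambda_n-\lambda_m|\ge c\jb n^q\qquad\text{whenever }0<|n-m|\le\jb n^\delta .$$
\end{description}
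Thus $P$ is a translation invariant polynomial of order $q$, reversible under $u(x)\mapsto\overline{u(-x)}$. The gap condition concerns only \emph{neighbouring} sites. Distant sites may have equal eigenvalues.

Let $\jb{u,v}=\sum\bar u_nv_n$ and $\varpi(u,v)=\operatorname{Im}\jb{u,v}$. For a positive sequence $\xi$ with $\sum\jb n^{2s}\xi_n^2<\infty$, let $T_\xi=\{z\in H^s:|z_n|=\xi_n\text{ for all }n\}$.

\begin{defn}\label{def:kam}
A set $\mathcal T\subset H^s$ is a \emph{full dimensional KAM torus} of \eqref{eq} if there are a homeomorphism $f:T_\xi\to\mathcal T$, real-linear operators $L(z)$ on $H^s$, and $\omega\in\R^{\Z^d}$ with the following properties.
\begin{enumerate}
\item[(a)] Each $L(z)$ is invertible and preserves $\varpi$. Both $L$ and $L^{-1}$ are uniformly bounded and strongly continuous on $T_\xi$, and
$$\|f(z')-f(z)-L(z)(z'-z)\|_{H^s}=o(\|z'-z\|_{H^s})\quad\text{as }z'\to z\text{ in }T_\xi .$$
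\item[(b)] For every $z\in T_\xi$, the function $t\mapsto f\big((e^{-\ii\omega_nt}z_n)_n\big)$ solves \eqref{eq}.
\item[(c)] There is $\psi\in\ell^1(\Z^d)$ such that $|(L(z)(\zeta e^{\ii n\cdot x}))_m|\le|\zeta|\,(\psi(m-n)+\psi(m+n))$ for all $z,n,m$ and $\zeta\in\mathbb C$.
\end{enumerate}
\end{defn}

Property (a) is the definition of a full dimensional torus in \cite{WY26a}, adapted there from Bernier and Procesi \cite{BP26}. Property (c) is an additional requirement: the deformation has summable off-diagonal decay. It allows arbitrary phases on the modes, and it does not require $L$ to be close to the identity.

\begin{thm}\label{thm:main}
Let $d\ge1$ and assume {\rm(H1)} and {\rm(H2)}. For $\mathbb P$-almost every $V\in\mathcal Q$, every neighbourhood of $0$ in $C^\infty(\T^d)$ contains a set which is a full dimensional KAM torus of \eqref{eq} in $H^s$ for all $s\ge0$. Its frequencies are rationally independent, and all solutions on it are almost periodic and not quasi-periodic.
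\end{thm}

To our knowledge, this is the first construction of full dimensional tori for a non-integrable PDE with an unbounded nonlinearity in dimension $d\ge2$. To see how far the method can go, consider
\begin{equation}\label{model}
\ii\partial_tu=|D+\alpha|^pu+V*u+\tfrac12\,\bar u\;\mathsf m(D)(u^2),\qquad p>0,\quad\alpha\in\R^d .
\end{equation}
Here either $\mathsf m(n)=|n|^q$ with $q>0$, or $\mathsf m(D)=-\ii\partial_{x_1}$ and $q=1$. The vector $\alpha$ is a constant magnetic potential, or equivalently a Bloch boundary condition. Equation \eqref{dnls} is the second case with $p=2$ and $\alpha=0$.

\begin{thm}\label{thm:crit}
Let $d\ge2$.
\begin{enumerate}
\item[(i)] If $q<p-2$, the conclusion of Theorem \ref{thm:main} holds for \eqref{model} for almost every $\alpha$. If $q<p-d-1$, it also holds with $|D+\alpha|^p$ replaced by $(-\Delta_g)^{p/2}$, for almost every flat metric $g$. Both statements remain true for any nonlinearity satisfying {\rm(H1)}.
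\item[(ii)] If $q>p-2$, then for every $\alpha$, every real sequence $V_n=o(|n|^q)$ and every $s>d+p+q+3$, equation \eqref{model} has no full dimensional KAM torus in $H^s$, of any size.
\end{enumerate}
\end{thm}

\begin{cor}\label{cor}
Equation \eqref{dnls} has full dimensional KAM tori for almost every $V$ in each of the following cases:
\begin{enumerate}
\item[(i)] $d=1$;
\item[(ii)] $d$ is arbitrary and $-\Delta$ is replaced by $|D+\alpha|^p$, for $p>3$ and almost every $\alpha$;
\item[(iii)] $d$ is arbitrary and a suitable fixed real Fourier multiplier of order $1+\varepsilon$ is added to $-\Delta$, where $\varepsilon>0$ is arbitrary.
\end{enumerate}
For $d\ge2$, neither the exponent $3$ in {\rm(ii)} nor the exponent $1$ in {\rm(iii)} can be lowered. In particular, for $d\ge2$ equation \eqref{dnls} itself has no smooth full dimensional KAM torus for any bounded $V$.
\end{cor}

Case (i) is the theorem of \cite{WY26a}, with smooth instead of analytic solutions and with potentials of arbitrary polynomial decay. Case (ii) includes the fourth order DNLS equation in every dimension.

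\subsection{Historical remarks on almost periodic solutions}
For bounded nonlinearities on the circle, almost periodic solutions go back to Bourgain \cite{Bou96,Bou05} and P\"oschel \cite{Pos02}. The admissible decay of the actions was slowed in \cite{Con24}, and sparse tori of finite regularity were built in \cite{BMP23}. External parameters were removed in \cite{BGR24}, and for full dimensional tori in \cite{BP26}. Tong and Li \cite{TL26} proved a nonpersistence result related to Kuksin's question \cite{Kuk04} on polynomial decay. In higher dimension, the preprint \cite{CWW21} concerns the Schr\"odinger equation without derivatives in the nonlinearity.

For unbounded nonlinearities, the KAM results on infinite dimensional tori that we know are all one dimensional. Besides \cite{WY26a}, they concern a fifth order KdV equation \cite{GH17} and a forced Airy equation \cite{CMP21}. Recently, sparse tori without external parameters were found for perturbed mKdV \cite{WY26b} and Benjamin--Ono \cite{Hua26} equations.

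\subsection{Obstacle and strategy}
As in \cite{Pos02,WY26a}, we excite one mode at a time. At each stage we correct an embedded torus and a Floquet frame along it by Newton's method. This formulation comes from the parameterization method \cite{LV11}, and we use it with Moser's smoothing \cite{Mos66}.

\subsubsection{About the homological equations}
Following Kuksin \cite{Kuk97}, we let the normal frequencies $\Omega_n(\theta)$ depend on the angles. Their oscillation has size $|n|^q$. For $d\ge2$ the spectrum is crowded, and $\Omega_n(\theta)$ can cross $\Omega_m(\theta)$ for many pairs $(n,m)$ as $\theta$ varies. We allow these crossings, and measure the $k$-th harmonic of the $(n,m)$ entry of a matrix with the weight $|k|+|n-m|^A$. If $|n-m|>|n|^\delta$, the integrating factor oscillates with frequency about $|n|^q\le|n-m|^A$, so off-diagonal decay pays for it. For neighbouring sites, the gap gives an expansion to all orders.

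\subsubsection{About the modulation of frequencies}
The construction in \cite{WY26a} propagates an asymptotic expansion of the frequencies. We need none. In the norm $\sup\jb n^{-q}|V_n|$, the frequency map is Lipschitz close to a translation. This is enough to estimate every resonant set, by moving $V$ in a direction adapted to the resonance.

\subsubsection{About adding an angle}
We remove the angle dependence of a normal frequency only when its mode is excited. This device is due to Wu and Yuan \cite{WY26a}.

\subsubsection{About the critical order}
If $q>p-2$, a wave packet at frequency $R\be_1$ feels the potential $R^q|u|^2$ before dispersion acts transversally. It therefore spreads in frequency, which is incompatible with property (c) unless $|u|^2$ is very special. The wave packets are those used in Mizohata's well-posedness condition \cite{Miz85}. The separation of eigenvalues by a generic $\alpha$, used in Theorem \ref{thm:crit}(i), is familiar from Bloch theory.

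\subsection{Remarks and outlook}
The finite stages of the proof give reducible quasi-periodic solutions for any finite set of tangential sites. As in \cite{Pos02,WY26a,BP26}, our amplitudes $\xi_n$ decay very fast, so we say nothing on Kuksin's question. Theorem \ref{thm:crit} leaves open the case $q=p-2$, and part (ii) does not exclude tori that violate property (c).

Section \ref{s2} sets up the norms. Sections \ref{s3}--\ref{s5} add one mode to a torus, and Section \ref{s6} contains the measure estimate. Theorem \ref{thm:main} is proved in Section \ref{s7}. Theorem \ref{thm:crit} and Corollary \ref{cor} are proved in Section \ref{s8}.

\section{Some functional analysis}\label{s2}

Let $J\subset\Z^d$ be a finite set of \emph{tangential} sites, $\nu=\#J$ and $\theta\in\T^J$. The other sites are \emph{normal}. We write $[\,\cdot\,]$ for the mean in $\theta$, and $\cD_j=-\ii\partial_{\theta_j}$, $\cD_\omega=\sum_{j\in J}\omega_j\cD_j$. Let $\be_n^\pm$ be the basis vector of $\mathbb C^{\mathcal Z}$ at $(n,\pm)$, and let $\Sigma=\operatorname{diag}(\sigma_a)$.

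All objects depend on $V$ in a compact set $\Pi\subset\mathcal Q$. We use the distance $\|V-V'\|_*=\sup_n\jb n^{-q}|V_n-V_n'|$, which induces the product topology on $\mathcal Q$. For a scalar function of $V$, the norm $|g|_\Pi=\sup|g|+\operatorname{Lip}(g)$ is submultiplicative.

\subsection{Norms}
Put $A=\max\{1,q/\delta\}$ and $w(k,m)=1+|k|+|m|^A$, where $|k|=\sum|k_j|$. For a vector $y=(y_a(\theta))$ and a matrix $X=(X_{ab}(\theta))$ define
$$\|y\|_s=\sum_{k,a}w(k,\iota(a))^s|\hat y_a(k)|_\Pi,\qquad
\|X\|_s=\sum_{k,m}w(k,m)^s\sup_{\iota(a)-\iota(b)=m}|\hat X_{ab}(k)|_\Pi ,$$
and $\|X\|_{s,q}=\|X\jb D^{-q}\|_s$, where $\jb D=\operatorname{diag}\jb a$. The weight of a sum of $r$ terms is at most $2r^A$ times the largest of their weights. Hence, for a matrix or vector $Y$,
\begin{equation}\label{tame}
\begin{gathered}
\|XY\|_s\le C_s(\|X\|_s\|Y\|_0+\|X\|_0\|Y\|_s),\qquad\|e^X-1\|_s\le C_s\|X\|_s\quad\text{if }\|X\|_0\le1,\\
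\|\jb D^qX\jb D^{-q}\|_s\le C\|X\|_{s+1},\qquad\|\jb D^qy\|_s\le\|y\|_{s+1}.
\end{gathered}
\end{equation}
Let $\Gamma_N$ keep the coefficients with $w\le N$. In each of the three norms,
\begin{equation}\label{trunc}
\|\Gamma_NY\|_{s'+s}\le N^s\|Y\|_{s'},\qquad\|(1-\Gamma_N)Y\|_0\le N^{-s}\|Y\|_s .
\end{equation}

Let $H=\sum(\lambda_n+V_n)u_{(n,+)}u_{(n,-)}+P$, and set $(\nabla H)_a=\partial H/\partial u_{\bar a}$ and $H''_{ab}=\partial^2H/\partial u_{\bar a}\partial u_b$. Then \eqref{eq} reads $\ii\dot u=\Sigma\nabla H(u)$. By (H1), $|P_{\bar aba_3\dots a_r}|\le C\jb b^q\prod_{i\ge3}\jb{a_i}^C$. So there is $s_0$ such that each multilinear form $\mathcal B$ occurring in $P''$ satisfies
\begin{equation}\label{nl}
\|\mathcal B(y^1,\dots,y^{r-2})\|_{s,q}\le C_s\sum_i\|y^i\|_{s+s_0}\prod_{l\ne i}\|y^l\|_{s_0}.
\end{equation}
The forms occurring in $\nabla P$ are multiples of $\mathcal B(y^1,\dots,y^{r-2})y^{r-1}$. We take $s_0$ so large that $\lambda(D)+V*$ also loses at most $s_0$ derivatives. We use \eqref{tame}--\eqref{nl} without further comment.

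\subsection{Tori and frames}
A vector or matrix is \emph{admissible} if its Fourier coefficients in $\theta$ are real and $y_{\bar a}=\overline{y_a}$, respectively $X_{\bar a\bar b}=\overline{X_{ab}}$. A \emph{frame} is an admissible matrix $\Phi$ with inverse $\Phi^{-1}=\Sigma\Phi^*\Sigma$. A \emph{normal form} is a Hermitian admissible matrix
$$\cN=\Omega+\mathsf T,\qquad\mathsf T=\begin{pmatrix}\mathsf T_0&\mathsf T_0\\ \mathsf T_0&\mathsf T_0\end{pmatrix}.$$
Here $\Omega$ is diagonal, with real entries $\Omega_{(n,\pm)}=\Omega_n(\theta)$ that vanish for $n\in J$. The matrix $\mathsf T$ is constant and supported on $J\times\{\pm1\}$, and $\mathsf T_0$ is real symmetric. Note that $(\Sigma\mathsf T)^2=0$ and that $\mathsf T$ annihilates the vectors $(y,-y)$.

A \emph{state} $\cX=(K,\omega,\Phi,\cN)$ consists of an admissible vector $K$, frequencies $\omega\in\R^J$, a frame and a normal form. We extend $\omega$ to $\Z^d$ by setting $\omega_n=[\Omega_n]$ for $n\notin J$. Let $\Delta$ be the diagonal matrix with entries $\omega_n-\lambda_n-V_n$ for $n\in J$ and $\Omega_n-\lambda_n-V_n$ for $n\notin J$. We require $\|K\|_s$, $\|\Phi\|_s$, $\|\Delta\|_{s,q}$ and $|\mathsf T|_\Pi$ to be finite for all $s$. The \emph{errors} of the state are
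\begin{equation}\label{errors}
F=\Sigma\nabla H(K)-\cD_\omega K,\qquad E=\Phi^*\big(H''(K)\Phi-\Sigma\cD_\omega\Phi\big)-\cN .
\end{equation}
The vector $\Sigma F$ is admissible, and $E$ is Hermitian and admissible. If $F=0$, then $K(\theta-\omega t)$ solves \eqref{eq}. The linearized operator $\mathcal L=\Sigma H''(K)-\cD_\omega$ satisfies
\begin{equation}\label{conj}
\mathcal L\Phi y=\Phi\big(\Sigma(\cN+E)-\cD_\omega\big)y,\qquad\mathcal L\cD_jK=\cD_jF .
\end{equation}

Put $\tau=\nu+2d+\kappa+1$. The Diophantine conditions are
\begin{equation}\label{dioph}
|(k+l)\cdot\omega|\ge\gamma\,(\jb k\jb l)^{-\tau},\qquad k\in\Z^J,\quad l\in\Z^{\Z^d\setminus J},\quad\sum|l_n|\le2,\quad k+l\ne0,
\end{equation}
where $\jb k=\max\{1,|k|\}$, and $\jb l$ is the largest $\jb n$ with $l_n\ne0$ (equal to $1$ if $l=0$). Let $c_0=\min\{c,1\}/8$. A state is \emph{exact}, with amplitudes $\xi_j>0$ $(j\in J)$, if \eqref{dioph} holds on $\Pi$ for some $\gamma>0$ and
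\begin{equation}\label{exact}
F=0,\qquad E=0,\qquad\|\Delta\|_{0,q}<c_0,\qquad\cD_jK=\xi_j\Phi(\be_j^+-\be_j^-)\quad(j\in J).
\end{equation}

\section{The homological equations}\label{s3}

Call a vector \emph{nonresonant} if its tangential components have zero mean. Call a matrix nonresonant if its tangential block has zero mean and its normal diagonal entries vanish. We solve
\begin{equation}\label{hom}
(\Sigma\cN-\cD_\omega)h=g,\qquad[\Sigma\cN,X]-\cD_\omega X=-\Sigma G .
\end{equation}

\begin{lem}\label{lem:hom}
Let $s_1\ge2\tau+2$. Suppose that
$$\|\Delta\|_{0,q}\le c_0,\qquad|\mathsf T|_\Pi\le C_0,\qquad\|\Delta\|_{s_1+s,q}\le C_sN^s\quad(s\ge0),$$
and that \eqref{dioph} holds with $\gamma=N^{-1/40}$, where $N$ is large. Let $N\le N'\le N^2$ and $M=N'N^{1/10}$. For nonresonant $g=\Gamma_{N'}g$ and $G=\Gamma_{N'}G$, the equations \eqref{hom} have unique smooth nonresonant solutions, and
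$$\|h\|_s\le C'_sN^CM^s\|g\|_0,\qquad\|X\|_s\le C_s'N^CM^s\|G\|_{0,q}.$$
The exponent $C$ does not depend on $s$, and neither $C$ nor $C_s'$ depends on $N$. If $\Sigma g$ is admissible, so is $h$. If $G$ is Hermitian and admissible, then $e^X$ is a frame.
\end{lem}

\begin{proof}
Without $\mathsf T$, each component of \eqref{hom} is a scalar equation
\begin{equation}\label{scalar}
(\mu(\theta)-\cD_\omega)x=\phi,\qquad\mu=\sigma_a\Omega_a\quad\text{or}\quad\mu=\sigma_a\Omega_a-\sigma_b\Omega_b .
\end{equation}
Let $R=\jb a$ or $R=\max\{\jb a,\jb b\}$, respectively. By nonresonance there are two cases. Either $[\mu]=l\cdot\omega$ with $l\ne0$ as in \eqref{dioph} and $\jb l\le R$, or $\mu=0$ and $[\phi]=0$. Write $|x|_r=\max_{|r'|\le r}\sup_\theta|\partial_\theta^{r'}x|_\Pi$.

\emph{Step 1: the integrating factor.} Let $M_*\ge\max\{N,\gamma^{-2}R^q\}$. We claim that
\begin{equation}\label{step1}
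|\phi|_r\le C_rM_*^r\ \text{ for all }r\quad\Longrightarrow\quad|x|_r\le C_r'M_*^{r+C}\ \text{ for all }r .
\end{equation}
By \eqref{dioph},
\begin{equation}\label{div}
\big|1/((k+l)\cdot\omega)\big|_\Pi\le C\gamma^{-2}(\jb k\jb l)^{2\tau}(\jb k+\jb l^q).
\end{equation}
Let $\beta$ be the zero mean solution of $\cD_\omega\beta=\mu-[\mu]$. It is purely imaginary, because $\mu$ is real. For $r\ge1$,
$$|\beta|_r\le C\gamma^{-2}R^q\|\Delta\|_{r+2\tau+1,q}\le C_r\gamma^{-2}R^qN^{r-1}\le C_rM_*^r .$$
Also $|e^{\pm\beta(\theta)}|_\Pi\le1+|\beta(\theta)|_\Pi\le CM_*$. The chain rule now gives $|e^{\pm\beta}|_r\le C_rM_*^{r+1}$. The unique solution of \eqref{scalar}, taken with zero mean when $\mu=0$, is
$$x=e^\beta([\mu]-\cD_\omega)^{-1}e^{-\beta}\phi .$$
By \eqref{div}, the middle operator loses $2\tau+\nu+2$ derivatives and a factor $C\gamma^{-2}R^{2\tau+q}\le CM_*^C$. This proves \eqref{step1}.

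If $R^q\le N'N^{1/20}$, we can take $M_*=M$. This covers all nonzero components of $g$, and all nonzero entries of $G$ with a tangential index. Indeed, in those cases $R^q\le CN'$, since $q\le A$.

\emph{Step 2: the gap.} Consider a nonzero entry of $G$ with $R^q>N'N^{1/20}$. Then
$$|\iota(a)-\iota(b)|\le (N')^{1/A}\le R^{q/A}\le R^\delta .$$
So $a$ and $b$ are distinct normal indices, both of large modulus. By (H2), $|\sigma_a\lambda_a-\sigma_b\lambda_b|\ge cR^q$; for opposite signs we use the lower bound on $\lambda_n$. Since $\|\Delta\|_{0,q}\le c/8$ and $V$ is bounded, $|\mu|\ge cR^q/2$ everywhere. The Lipschitz constant of $\mu$ is at most $CR^q$, and its derivatives of order $r\ge1$ have norm at most $C_rR^qN^r$. Therefore $|1/\mu|_r\le C_rR^{-q}N^r$.

Normalize $\phi$ so that $|\phi|_r\le(N')^r$, and put $\phi_i=(\cD_\omega\mu^{-1})^i\phi$. From $R^q\ge(N')^{41/40}$ we get
$$|\phi_i|_r\le C_{i,r}(N'R^{-q})^i(N')^r\le C_{i,r}R^{-iq/41}(N')^r .$$
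For any $i_0$ we have $x=\mu^{-1}\sum_{i<i_0}\phi_i+x'$, where $(\mu-\cD_\omega)x'=\phi_{i_0}$. Applying \eqref{step1} with $M_*=R^{2q}$ gives
$$|x'|_r\le C_{i_0,r}R^{2q(r+C)-i_0q/41}.$$
Choosing $i_0$ large in terms of $r$, we obtain $|x|_r\le C_rR^{-q}(N')^r$.

\emph{Step 3: conclusion.} We have $|G_{ab}|_r\le R^q(N')^r\|G\|_{0,q}$. So when $\mathsf T=0$, Steps 1 and 2 both give
\begin{equation}\label{entry}
|X_{ab}|_r\le C_rN^CM^r\|G\|_{0,q}.
\end{equation}
In general, put $\mathcal A=\ad_{\Sigma\Omega}-\cD_\omega$ and $\mathcal T_1=\ad_{\Sigma\mathsf T}$. These operators commute and preserve nonresonance, and $\mathcal T_1^3=0$. Hence
$$X=-(\mathcal A^{-1}-\mathcal T_1\mathcal A^{-2}+\mathcal T_1^2\mathcal A^{-3})\Sigma G .$$
The last two terms involve only entries with a tangential index. To these we apply \eqref{step1} repeatedly with $M_*=M$, and \eqref{entry} follows again.

The entries of $X$ vanish unless $|\iota(a)-\iota(b)|^A\le CN'$, and $|\hat X_{ab}(k)|_\Pi\le C_r\jb k^{-r}|X_{ab}|_r$. Taking $r=\lceil s\rceil+\nu+1$ and $r=\nu+1$ and summing gives the bound on $\|X\|_s$. The equation for $h$ is treated in the same way, using only Step 1.

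Finally, under the symmetry assumptions, the equations are invariant under three operations: conjugation of the Fourier coefficients, the map $h_a\mapsto\overline{h_{\bar a}}$ (respectively $X_{ab}\mapsto\overline{X_{\bar a\bar b}}$), and the map $X\mapsto-\Sigma X^*\Sigma$. By uniqueness, $h$ and $X$ are admissible and $X=-\Sigma X^*\Sigma$. So $e^X$ is a frame.
\end{proof}

\section{The new torus and the new frame}\label{s4}

\subsection{Exciting a mode}\label{s41}
Let $\cX^-$ be an exact state on $\Pi^-$ with tangential set $J^-$. Let $n_*\notin J^-$ and $J=J^-\cup\{n_*\}$. The new amplitude is $\xi=\xi_{n_*}$, with $0<\xi\le\min\{1,\xi_j:j\in J^-\}$. Until the end of Section \ref{s5}, constants may depend on $\cX^-$ and $n_*$, but never on $\xi$.

Let $\beta_{n_*}$ be the smooth, purely imaginary, zero mean solution on $\T^{J^-}$ of
$$\cD_{\omega^-}\beta_{n_*}=\Omega^-_{n_*}-\omega^-_{n_*}.$$
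Let $\mathcal R$ be the diagonal frame with entries $e^{\pm(\ii\theta_{n_*}+\beta_{n_*})}$ at $(n_*,\pm)$ and $1$ elsewhere. Define the state $\cX_0$ by
\begin{equation}\label{init}
\Phi_0=\Phi^-\mathcal R,\qquad K_0=K^-+\xi\Phi_0(\be_{n_*}^++\be_{n_*}^-),\qquad\omega_0=(\omega^-_j)_{j\in J}.
\end{equation}
Its normal form $\cN_0$ is $\cN^-$ with $\Omega^-_{n_*}$ replaced by $0$. The choice of $\beta_{n_*}$ makes both errors of $(K^-,\omega_0,\Phi_0,\cN_0)$ vanish. By \eqref{conj}, $K_0-K^-$ then lies in the kernel of the operator linearized at $K^-$. Consequently
\begin{equation}\label{init2}
\|F_0\|_s\le C_s\xi^2,\qquad\|E_0\|_{s,q}\le C_s\xi,\qquad\|\Delta_0\|_{0,q}\le\|\Delta^-\|_{0,q}<c_0 .
\end{equation}

We measure errors by $\epsilon=\xi^{-1}\|F\|_0+\|E\|_{0,q}$, and distances by
$$\dist_s(\cX,\tilde\cX)=\frac{\|K-\tilde K\|_s}{\xi}+\sum_{j\in J}\frac{\xi_j}{\xi}|\omega_j-\tilde\omega_j|_\Pi+\|\Phi-\tilde\Phi\|_s+\|\cN-\tilde\cN\|_{s,q}.$$
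Fix $s_1=\max\{s_0+3,2\tau+2\}$, and put $v_j=\xi_j^{-1}\Phi^{-1}\cD_jK$. By \eqref{exact} and \eqref{init}, if $\dist_{s_1}(\cX,\cX_0)\le1$ then
\begin{equation}\label{vj}
\|v_j-(\be_j^+-\be_j^-)\|_1\le C\big(\dist_{s_1}(\cX,\cX_0)+\xi\big).
\end{equation}
Since $\Sigma v_j$ is admissible, the tangential mean of $v_j$ is $(\mathsf Me_j,-\mathsf Me_j)$ for a real $J\times J$ matrix $\mathsf M$; here $(e_j)$ is the basis of $\R^J$. Fix $\varrho\in(0,1)$ so small that, for small $\xi$,
\begin{equation}\label{near}
\dist_{s_1}(\cX,\cX_0)\le\varrho
\end{equation}
implies $\|\Delta\|_{0,q}<c_0$ and $|\mathsf M^{-1}|_\Pi\le C$. Below, $\cX$ satisfies \eqref{near} and the hypotheses of Lemma \ref{lem:hom}.

\subsection{The new torus}\label{s42}
The tangential mean of $\Phi^{-1}F$ also has the form $(y,-y)$ with $y$ real. So there is a unique $\omega'\in\R^J$ for which
$$g=-\Phi^{-1}F+\sum_{j\in J}\xi_j\omega_j'v_j$$
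is nonresonant. It satisfies
\begin{equation}\label{g}
\sum_j\xi_j|\omega'_j|_\Pi+\|g\|_0\le C\xi\epsilon .
\end{equation}
Let $h$ solve $(\Sigma\cN-\cD_\omega)h=\Gamma_{N^{1.1}}g$, and put $K_+=K+\Phi h$ and $\omega_+=\omega+\omega'$. Using \eqref{conj} and $F-\cD_{\omega'}K=-\Phi g$, we find
\begin{equation}\label{Fplus}
F_+=-\Phi(1-\Gamma_{N^{1.1}})g+\Phi\Sigma Eh-\cD_{\omega'}(\Phi h)+\Sigma\big(\nabla P(K_+)-\nabla P(K)-P''(K)\Phi h\big).
\end{equation}

\subsection{The new frame}\label{s43}
After this change, the error of the old frame is
\begin{equation}\label{Etilde}
\tilde E=E+\Phi^*\big(P''(K_+)-P''(K)\big)\Phi-\Phi^*\Sigma\cD_{\omega'}\Phi .
\end{equation}
For any Hermitian admissible matrix $Z$, the mean of the tangential block splits uniquely as
$$\begin{pmatrix}\mathsf S&\mathsf S\\ \mathsf S&\mathsf S\end{pmatrix}+\begin{pmatrix}\mathsf B&-\mathsf B\\-\mathsf B&\mathsf B\end{pmatrix},\qquad\mathsf S,\mathsf B\text{ real symmetric}.$$
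Denote the second summand by $Z^\flat$. The map $Z\mapsto Z^\flat$ is a bounded projection. We can thus write
$$\Gamma_{N^{1.3}}\tilde E=\cN'+\tilde E^\flat+G,$$
with $\cN'$ a normal form and $G$ nonresonant. Let $X$ solve the second equation in \eqref{hom}, and put $\Phi_+=\Phi e^X$ and $\cN_+=\cN+\cN'$. Set
$$Y=[\Sigma\cN,X]-\cD_{\omega_+}X=-\Sigma G-\cD_{\omega'}X .$$
The $t$-derivative of $e^{-tX}\Sigma\cN e^{tX}-e^{-tX}\cD_{\omega_+}e^{tX}$ is $e^{-tX}Ye^{tX}$. Hence
\begin{equation}\label{Eplus}
\Sigma(E_+-\tilde E^\flat)=\Sigma(1-\Gamma_{N^{1.3}})\tilde E-\cD_{\omega'}X+\big(e^{-X}\Sigma\tilde Ee^X-\Sigma\tilde E\big)+\int_0^1\big(e^{-tX}Ye^{tX}-Y\big)\,dt .
\end{equation}

The term $\tilde E^\flat$ has been neither removed nor put into the normal form. The next lemma shows that it is controlled by the other errors.

\begin{lem}\label{lem:flat}
Every state satisfying \eqref{near} satisfies $\|E^\flat\|_{0,q}\le C\big(\xi^{-1}\|F\|_0+\|E-E^\flat\|_{0,q}\big)$.
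\end{lem}

\begin{proof}
By \eqref{conj}, $(\Sigma(\cN+E)-\cD_\omega)v_j=\xi_j^{-1}\Phi^{-1}\cD_jF$. Take the mean of the components in $J\times\{+\}$. The terms with $\cD_\omega$ and $\Omega$ vanish. So does the term with $\mathsf T$, because the tangential mean of $v_j$ is $(\mathsf Me_j,-\mathsf Me_j)$. If $\mathsf B$ is the matrix defining $E^\flat$, an integration by parts gives, on these components,
$$2\mathsf B\mathsf Me_j=-\xi_j^{-1}[(\cD_j\Phi^{-1})F]-[(E-E^\flat)v_j].$$
Now use $\xi_j\ge\xi$, \eqref{vj} and the bound on $\mathsf M^{-1}$.
\end{proof}

\section{Iterative lemma}\label{s5}

Let $N_i=N_0^{(3/2)^i}$ and $\Pi_0=\Pi^-$. Given $\cX_i$ on $\Pi_i$, let $\Pi_{i+1}\subset\Pi_i$ be the compact set on which its frequencies satisfy \eqref{dioph} with $\gamma=N_i^{-1/40}$. Define $\cX_{i+1}$ on $\Pi_{i+1}$ by Sections \ref{s42} and \ref{s43}, with $N=N_i$.

\begin{lem}\label{lem:iter}
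Let $B$ be large, then $N_0$ large in terms of $B$, and then $\xi$ small in terms of $B$ and $N_0$. For all $i\ge0$:
\begin{enumerate}
\item[(i)] $\dist_{s_1}(\cX_i,\cX_0)\le\sum_{l<i}N_l^{-1}\le\varrho$;
\item[(ii)] $\|\cN_i-\cN_0\|_{s_1+s,q}\le N_i^s$ for all $s\ge0$;
\item[(iii)] $\epsilon_i\le N_i^{-B}$.
\end{enumerate}
Moreover, for all $s\ge0$,
\begin{equation}\label{rec}
\dist_s(\cX_{i+1},\cX_i)\le C_sN_i^{1.4s+C}\epsilon_i,\qquad\epsilon_{i+1}\le C_s\big(N_i^{C-s/10}+N_i^C\epsilon_i^2\big).
\end{equation}
The constants $C_s$ and $C$ are independent of $i,B,N_0,\xi$, and $C$ is independent of $s$.
\end{lem}

\begin{proof}
For $i=0$, (i)--(iii) follow from \eqref{init2}. Assume that they hold up to the index $i$, and drop this index. We write $\lesssim$ for an inequality up to a constant $C_s$ as in the statement.

\emph{The corrections.} By (i) and (ii), Lemma \ref{lem:hom} applies with constants of this kind. Together with \eqref{g} and \eqref{Etilde}, it gives successively
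\begin{equation}\label{corr}
\xi^{-1}\|h\|_s\lesssim N^{1.2s+C}\epsilon,\qquad\|\tilde E\|_{0,q}\lesssim N^C\epsilon,\qquad\|X\|_s+\|G\|_{s,q}+\|\cN'\|_{s,q}\lesssim N^{1.4s+C}\epsilon .
\end{equation}
The norms of $K$ and $\Phi$ enter here only with indices at most $s_1$. If $B$ and $N_0$ are large, (iii) and \eqref{corr} give $\dist_{s_1}(\cX_+,\cX)\le N^{-1}$. This proves (i) at $i+1$. Since $\cN'$ is truncated at $N^{1.3}$, we also have $\|\cN'\|_{s_1+s,q}\le N^{1.3s-1}$. Summing over the steps proves (ii) at $i+1$.

\emph{The high norms.} The bounds \eqref{corr} hold at every step $l\le i$. Therefore
$$\|\Phi_{l+1}\|_s\le(1+C_sN_l^{-1})\|\Phi_l\|_s+C_sN_l^{1.4s-1},$$
and so $\|\Phi_l\|_s\lesssim N_l^s$. It follows that $\xi^{-1}\|K_{l+1}-K_l\|_s\lesssim N_l^{1.2s+C}\epsilon_l$. This yields the first inequality in \eqref{rec}, and also $\|K-K^-\|_s\lesssim\xi N^s$.

The error $F$ vanishes at $K^-$, which does not depend on $\theta_{n_*}$. Hence
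$$F=\Sigma\big(\nabla H(K)-\nabla H(K^-)\big)-\cD_\omega(K-K^-)-\sum_{j\in J^-}(\omega_j-\omega_j^-)\cD_jK^- .$$
By (i), $|\omega_j-\omega_j^-|_\Pi\le C\xi$ for $j\in J^-$. Thus
\begin{equation}\label{highg}
\|F\|_s+\|g\|_s\lesssim\xi N^{s+C}.
\end{equation}
From \eqref{Etilde} we get $\|\tilde E-E\|_{s,q}\lesssim N^{1.2s+C}$. Then \eqref{Eplus} and \eqref{corr} give, at every step $l\le i$,
$$\|E_{l+1}\|_{s,q}\le C_s\|E_l\|_{s,q}+C_sN_{l+1}^{s+C}.$$
The constants in this recursion were obtained without any bound on the high norms of $E$. Since $(i+1)C_s^{i+1}\lesssim N_i$, it implies $\|E\|_{s,q}\lesssim N^{s+C+1}$. After enlarging $C$,
\begin{equation}\label{highE}
\|\tilde E\|_{s,q}\lesssim N^{1.2s+C}.
\end{equation}

\emph{The new errors.} By \eqref{highg} and \eqref{highE},
$$\xi^{-1}\|(1-\Gamma_{N^{1.1}})g\|_0+\|(1-\Gamma_{N^{1.3}})\tilde E\|_{0,q}\lesssim N^{C-s/10}.$$
Every other term in \eqref{Fplus} and \eqref{Eplus} contains two factors estimated by \eqref{g}, \eqref{corr} or $\|E\|_{0,q}\le\epsilon$. So, with $Z=E_+-\tilde E^\flat$,
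$$\xi^{-1}\|F_+\|_0+\|Z\|_{0,q}\lesssim N^{C-s/10}+N^C\epsilon^2 .$$
We have $E_+-E_+^\flat=Z-Z^\flat$, and $\cX_+$ satisfies \eqref{near}. Lemma \ref{lem:flat} now gives the second inequality in \eqref{rec}.

Take $B\ge2C+2$ and $s=10(C+\frac32B+1)$. Then $\epsilon_+\le2C_sN^{-3B/2-1}$, which is at most $N^{-3B/2}$ once $N_0\ge2C_s$. This proves (iii) at $i+1$.
\end{proof}

\begin{prop}\label{prop:add}
Let $s,\eta>0$. For every sufficiently small $\xi$ there are a compact set $\Pi\subset\Pi^-$ with $\mathbb P(\Pi^-\setminus\Pi)\le\eta$, and an exact state $\cX$ on $\Pi$ with amplitudes $(\xi_j)_{j\in J}$, such that $\dist_s(\cX,\cX_0)\le\eta$.
\end{prop}

\begin{proof}
We may assume $s\ge s_1$. Suppose that $\epsilon_i=O(N_i^{-b})$ for some $b\ge2C+2$. Then \eqref{rec} gives $\epsilon_i=O(N_i^{-(4b-2C)/3})$, and $(4b-2C)/3\ge b+\frac23$. Hence $\epsilon_i=O(N_i^{-b})$ for every $b$. So $\cX_i$ converges in all norms, on $\bigcap_i\Pi_i$, to a state with $F=0$ and $E=0$ that satisfies \eqref{near}.

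By taking $B\ge1.4s+C+1$ and $N_0$ large, we make the distance $\dist_s$ from the limit to $\cX_0$ as small as we wish. By Lemma \ref{lem:meas} below, the excluded parameters have measure at most $C\sum N_i^{-1/40}$. We remove one more set of small measure so that the limit frequencies satisfy \eqref{dioph} for some $\gamma>0$.

It remains to arrange the last identity in \eqref{exact}. By \eqref{conj}, $(\Sigma\cN-\cD_\omega)v_j=0$. The uniqueness for \eqref{scalar} shows that the normal components of $v_j$ vanish. Its nonzero tangential harmonics vanish too, since $\Sigma\mathsf T$ is nilpotent and $k\cdot\omega\ne0$. Thus $v_j=(\mathsf Me_j,-\mathsf Me_j)$.

Let $\mathsf C$ be the constant matrix that is the identity on the normal modes and acts on the tangential ones by
$$(y,-y)\mapsto(\mathsf My,-\mathsf My),\qquad(y,y)\mapsto\big((\mathsf M^{-1})^{t}y,(\mathsf M^{-1})^{t}y\big).$$
It is a frame, and $\mathsf C^*\mathsf T\mathsf C$ has the same form as $\mathsf T$. Replacing $(\Phi,\mathsf T)$ by $(\Phi\mathsf C,\mathsf C^*\mathsf T\mathsf C)$ gives an exact state. By \eqref{vj}, this last change is as small as we wish.
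\end{proof}

\section{Measure estimate}\label{s6}

\begin{lem}\label{lem:meas}
Let $\omega_n(V)$, $n\in\Z^d$, be real functions on a compact set $\Pi\subset\mathcal Q$ with $\operatorname{Lip}(\omega_n-V_n)\le\frac12\jb n^q$. For every finitely supported integer vector $\ell\ne0$ and every $b>0$,
$$\mathbb P\{V\in\Pi:|\ell\cdot\omega(V)|<b\}\le4b\max_{\ell_n\ne0}\jb n^\kappa .$$
In particular, \eqref{dioph} fails on a set of measure at most $C_J\gamma$, and the $\omega_n$ are rationally independent for almost every $V\in\Pi$.
\end{lem}

\begin{proof}
Let $W_n=\operatorname{sgn}(\ell_n)\jb n^q$ and $S=\sum|\ell_n|\jb n^q$, so that $\|W\|_*=1$. If $V$ and $V+tW$ lie in $\Pi$, then
$$|\ell\cdot\omega(V+tW)-\ell\cdot\omega(V)|\ge\tfrac12S|t| .$$
So on each line in the direction $W$, the resonant values of $t$ form a set of diameter at most $4b/S$.

Freeze the coordinates outside the support of $\ell$. The remaining ones range over a finite dimensional box, and each line enters this box through a face on which some $V_n$ is constant. For the lines entering through that face, the normalized volume element is $\jb n^{q+\kappa}dt$ times the normalized measure on the face. The resonant set therefore has measure at most $(4b/S)\sum_{\ell_n\ne0}\jb n^{q+\kappa}$. Fubini's theorem gives the first claim.

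The second claim follows because $\sum_{k,l}\jb k^{-\tau}\jb l^{\kappa-\tau}<\infty$. The third follows by letting $b\to0$.
\end{proof}

The hypothesis of the lemma holds for every state with $\|\Delta\|_{0,q}\le c_0$.

\section{Proof of the main theorem}\label{s7}

\subsection{Convergence and almost periodic dynamics}
Enumerate $\Z^d$ as $n_1,n_2,\dots$. Fix a small $\eta>0$ and put $\eta_\nu=4^{-\nu}\eta$. From now on the subscript $\nu$ counts tangential sites.

For $J=\emptyset$, take $K=0$, $\Phi=1$ and $\Omega_n=\lambda_n+V_n$. By Lemma \ref{lem:meas}, this state is exact on a compact set $\Pi_0$ with $\mathbb P(\Pi_0)\ge1-\eta$. We apply Proposition \ref{prop:add} repeatedly, with $n_*=n_\nu$, regularity $s=\nu+1+1/\eta$ and tolerance $\eta_\nu$. This gives exact states $(K_\nu,\omega^{(\nu)},\Phi_\nu,\cN_\nu)$ on decreasing compact sets, whose intersection $\Pi$ has measure at least $1-2\eta$.

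At each stage we choose $\xi_{n_\nu}$ so small that
$$\xi_{n_\nu}\le2^{-\nu}\jb{n_\nu}^{-\nu},\qquad\|K_\nu-K_{\nu-1}\|_{\nu+1/\eta}\le\eta_\nu .$$
One further smallness condition is imposed in \eqref{rnu} below.

Fix $V\in\Pi$, and identify admissible vectors with their $+$ components. The maps $K_\nu$ converge uniformly, in every $H^s$, to a continuous map $K$ on $\T^{\Z^d}$ with $\|K\|_{H^{1/\eta}}\le\eta$. We also have $|\omega_n^{(\nu)}-\omega_n^{(\nu-1)}|_\Pi\le\eta_\nu\jb n^q$. So the frequencies converge to limits $\omega_n$ that satisfy the hypothesis of Lemma \ref{lem:meas}. After removing a null set from $\Pi$, they are rationally independent.

Each function $K_\nu(\theta-\omega^{(\nu)}t)$ solves \eqref{eq}. These solutions are bounded in every $H^s$, and for each $t$ they converge to $K(\theta-\omega t)$. Passing to the limit in the integrated equation shows that $K(\theta-\omega t)$ is a solution. It is almost periodic, being the uniform limit of $K_\nu(\theta-\omega t)$.

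Define $f(z)=K(\theta)$ for $z=(\xi_ne^{\ii\theta_n})_n\in T_\xi$. Then (b) of Definition \ref{def:kam} holds.

\subsection{Symplectic deformation and full dimension}
Let $U$ be the diagonal matrix with entries $e^{\pm\beta_n}$ at $(n,\pm)$, where the $\beta_n$ are the phases from Section \ref{s41}. It is an isometry of every $H^s$ and is strongly continuous in $\theta$. Let $\mathcal R_\nu$ be the matrix $\mathcal R$ of stage $\nu$, and put
$$\Psi_\nu=\Phi_\nu(\mathcal R_1\cdots\mathcal R_\nu)^{-1}.$$
Then $\Psi_\nu-\Psi_{\nu-1}=(\Phi_\nu-\Phi_{\nu-1}\mathcal R_\nu)(\mathcal R_1\cdots\mathcal R_\nu)^{-1}$. The last factor is diagonal with entries of modulus one, so
$$\sum_m\jb m^\nu\sup_\theta\sup_{\iota(a)-\iota(b)=m}|(\Psi_\nu-\Psi_{\nu-1})_{ab}|\le\eta_\nu .$$
Thus $\Psi_\nu$ converges to a matrix $\Psi$, uniformly in $\theta$ and in operator norm on every $H^s$. The limit satisfies $\Psi^{-1}=\Sigma\Psi^*\Sigma$, and
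$$\|\Psi-\Psi_{\nu-1}\|_{H^s\to H^s}\le C_s\eta_\nu\qquad(\nu\ge s).$$
Put $L=\Psi U$. It satisfies (c), and all of (a) except the remainder estimate, which we prove now.

Write $z^\nu$ for the component of $z$ on the mode $n_\nu$, and $z^{\le\nu}=z^1+\dots+z^\nu$. By \eqref{exact} and \eqref{init},
\begin{equation}\label{diffK}
\partial_{\theta_{n_j}}K_\nu=\Psi_\nu U\,\partial_{\theta_{n_j}}z\quad(j\le\nu),\qquad K_\nu-K_{\nu-1}=\Psi_{\nu-1}Uz^\nu+\xi_{n_\nu}W_\nu ,
\end{equation}
with $\|W_\nu\|_{\nu+1}\le\eta_\nu$. Let $z,z'\in T_\xi$ and $y=z'-z$. Choose their angles so that $|\theta_n'-\theta_n|\le\frac\pi2|y_n|/\xi_n$. Put
$$r_\nu=(K_\nu-K_{\nu-1})(\theta')-(K_\nu-K_{\nu-1})(\theta)-(\Psi_{\nu-1}U)(\theta)\,y^\nu .$$
By \eqref{diffK},
$$r_\nu=\big((\Psi_{\nu-1}U)(\theta')-(\Psi_{\nu-1}U)(\theta)\big)(z')^\nu+\xi_{n_\nu}\big(W_\nu(\theta')-W_\nu(\theta)\big).$$
The restriction of $\Psi_{\nu-1}U$ to the mode $n_\nu$ is a smooth function of the first $\nu-1$ angles. It is known before $\xi_{n_\nu}$ is chosen. The amplitudes decrease, so for $\xi_{n_\nu}$ small enough
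\begin{equation}\label{rnu}
\|r_\nu\|_{H^\nu}\le C\eta_\nu\|y\|_{L^2},
\end{equation}
with an absolute constant $C$. For any integer $\mu\ge s$, evaluating $\Psi$, $\Psi_\nu$ and $U$ at $\theta$, we have
\begin{align*}
f(z')-f(z)-L(z)y={}&\big(K_\mu(\theta')-K_\mu(\theta)-\Psi_\mu Uy^{\le\mu}\big)+(\Psi_\mu-\Psi)Uy^{\le\mu}\\
&+\sum_{\nu>\mu}\big(r_\nu+(\Psi_{\nu-1}-\Psi)Uy^\nu\big).
\end{align*}
By the first identity in \eqref{diffK}, the first bracket is a Taylor remainder on a finite dimensional torus. Therefore
\begin{equation}\label{rem}
\|f(z')-f(z)-L(z)y\|_{H^s}\le C_\mu\|y\|_{L^2}^2+C_s4^{-\mu}\eta\|y\|_{H^s}.
\end{equation}
Letting first $y\to0$ and then $\mu\to\infty$ proves the remainder estimate in (a).

For $\mu=s=0$ the first bracket is absent, and \eqref{rem} gives
$$\|f(z')-f(z)\|_{L^2}\ge(1-C\eta)\|y\|_{L^2}.$$
So $f$ is injective. Since $T_\xi$ is compact, $f$ is a homeomorphism onto its image.

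Suppose that a solution $K(\theta-\omega t)$ were quasi-periodic. Its Bohr spectrum would then lie in a finitely generated group. By rational independence, the Fourier support of $K$ would also lie in a finitely generated group. So $K$ would depend on finitely many angles, contradicting injectivity.

Finally let $\eta\to0$ along a sequence. This proves Theorem \ref{thm:main}.\qed

\section{The critical order}\label{s8}

\subsection{Verification of the gap condition}
The nonlinearity of \eqref{model} comes from $P=\frac14\jb{u^2,\mathsf m(D)u^2}$, which satisfies (H1). Let $|n|$ be large, $j=n-m$ and $0<|j|\le|n|^\delta$.

For almost every $\alpha$ there is $\gamma>0$ with $\dist(2\alpha\cdot j,\Z)\ge\gamma|j|^{-d-1}$ for all $j\ne0$. Since $|n+\alpha|^2-|m+\alpha|^2\in2\alpha\cdot j+\Z$, we get
$$\big||n+\alpha|^p-|m+\alpha|^p\big|\ge c|n|^{p-2-(d+1)\delta}.$$
So (H2) holds for small $\delta$ if $q<p-2$.

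For a flat metric, $\lambda_n=(n\cdot\mathsf gn)^{p/2}$ with $\mathsf g$ positive definite, and $n\cdot\mathsf gn-m\cdot\mathsf gm=j\cdot\mathsf gk$ with $k=n+m\ne0$. Within a bounded set of symmetric matrices, $\{|j\cdot\mathsf gk|<b\}$ has measure at most $Cb/(|j||k|)$. By the Borel--Cantelli lemma, almost every $\mathsf g$ satisfies $|j\cdot\mathsf gk|\ge\gamma|j|^{-d}|k|^{1-d-\delta}$ for some $\gamma>0$ and all nonzero $j,k$. Then
$$|\lambda_n-\lambda_m|\ge c|n|^{p-d-1-(d+1)\delta}.$$
This proves Theorem \ref{thm:crit}(i), and also case (ii) of Corollary \ref{cor}.

For $d=1$ we have $|n^2-m^2|\ge|n|$, which gives case (i). For case (iii), take $\delta=\min\{\varepsilon/d,1/2\}$ and list the sites by nondecreasing $|n|$. At most $C\jb n^{d\delta}$ earlier sites $m$ satisfy $|m-n|\le\jb n^\delta$. We can therefore choose
$$\lambda_n\in\big[|n|^2,\ |n|^2+C'\jb n^{1+d\delta}\big]$$
at distance at least $\jb n$ from all the corresponding $\lambda_m$. Then (H2) holds with $q=1$. The remaining assertions of the corollary follow from Theorem \ref{thm:crit}(ii).

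\subsection{Proof of Theorem \ref{thm:crit}(ii)}
Suppose that $\mathcal T$ is a full dimensional KAM torus. Fix $z\in T_\xi$, and let $z(t)$ and $u(t)=f(z(t))$ be as in (b). Put
$$w^n(t)=L(z(t))\big(\ii\xi_n^{-1}z_n(t)e^{\ii n\cdot x}\big).$$
By (a), $u(t)$ is a $C^1$ function of the angle $\theta_n$, with derivative $\xi_nw^n(t)$. Differentiating the integrated equation gives
\begin{equation}\label{lin}
\ii\partial_tw^n=\mathcal S(t)w^n+\tfrac12\overline{w^n}\,\mathsf m(D)(u^2),\qquad\mathcal S(t)w=|D+\alpha|^pw+V*w+\bar u\,\mathsf m(D)(uw).
\end{equation}
The operator $\mathcal S(t)$ is symmetric. By (c),
\begin{equation}\label{loc}
|w^n_m(t)|\le\psi(m-n)+\psi(m+n)\qquad\text{for all }t .
\end{equation}

\emph{Step 1: the vectors $w^n(0)$ detect every function.} By (c), $L=L(z)$ is bounded on $L^2$. So is $L^{-1}$, because $\varpi(L^{-1}h,y)=\varpi(h,Ly)$. For $h\in H^s$ write
\begin{equation}\label{coord}
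(L^{-1}h)_n=(a_n+\ii b_n)z_n/\xi_n,\qquad a_n,b_n\in\R;\qquad\text{then }a_n=\varpi(h,w^n(0)).
\end{equation}
Let $a_n',b_n'$ be the coordinates of $\ii h$. Then $a_n^2+(a'_n)^2=|\jb{h,w^n(0)}|^2$, and
$$\|h\|_{L^2}^2=\varpi(h,\ii h)=\sum(a_nb_n'-b_na_n').$$
The Cauchy--Schwarz inequality gives
\begin{equation}\label{frame}
\|h\|_{L^2}^2\le C\sum_n|\jb{h,w^n(0)}|^2 .
\end{equation}

\emph{Step 2: $|u|^2$ is degenerate.} Let $\rho=|u(0)|^2$. Let $\rho^*$ be the average of $\rho$ in $x_1$ if $p\ge q+1$, and $\rho^*=\rho$ if $p<q+1$. We claim that $\rho^*$ is constant.

If not, choose a smooth function $\chi\ne0$ supported where $\nabla\rho^*\ne0$. Let $\be_1$ be the first basis vector of $\Z^d$, and let $R$ be a large integer. By \eqref{loc},
$$|\jb{e^{\ii Rx_1}\chi,w^n(0)}|\le\phi(n-R\be_1)+\phi(-n-R\be_1)$$
for a fixed $\phi\in\ell^1$. Together with \eqref{frame}, this gives $M,c'>0$ and sites $n=n(R)$ such that
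\begin{equation}\label{lower}
\min_\pm|n\pm R\be_1|\le M,\qquad|\jb{e^{\ii Rx_1}\chi,w^n(0)}|\ge c' .
\end{equation}

Put $c_R=pR^{p-1-q}$ and
$$\chi_R(\vartheta,x)=\chi(x-c_R\vartheta\be_1)\exp\Big(-\ii\int_0^\vartheta\rho(x-c_R\vartheta'\be_1)\,d\vartheta'\Big).$$
This function solves $\ii\partial_\vartheta\chi_R=-\ii c_R\partial_{x_1}\chi_R+\rho\chi_R$. For bounded $\vartheta$ it is bounded in $H^s$, uniformly in $R$. With $\lambda_n=|n+\alpha|^p$, we have for all $l\in\Z^d$
$$\lambda_{R\be_1+l}-\lambda_{R\be_1}=pR^{p-1}\,l\cdot\be_1+O(R^{p-2}\jb l^{p+2}),$$
$$\mathsf m(R\be_1+l)=R^q+O(R^{q-1}\jb l^{q+1}),\qquad V_{R\be_1+l}=o(R^q)\jb l^q .$$
Moreover $p-2<q$, and $|u(t)|^2\to\rho$ uniformly as $t\to0$. Hence the wave packet
$$h(t)=e^{\ii(Rx_1-\lambda_{R\be_1}t)}\chi_R(R^qt)$$
satisfies $\|\ii\partial_th-\mathcal S(t)h\|_{L^2}=o(R^q)$ as long as $R^qt$ stays bounded. The last term of \eqref{lin} is bounded in $L^2$. Thus $\frac d{dt}\jb{h,w^n}=o(R^q)$, and \eqref{lower} gives
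\begin{equation}\label{lower2}
|\jb{h(t),w^n(t)}|\ge c'-o(1)\qquad\text{for bounded }R^qt .
\end{equation}

Fix $\vartheta\in(2\pi/p)\mathbb N$. If $p\ge q+1$, choose $\vartheta_R\to\vartheta$ with $c_R\vartheta_R\in2\pi\Z$. If $p<q+1$, then $c_R\to0$, and we take $\vartheta_R=\vartheta$. In both cases
$$\chi_R(\vartheta_R)\to\chi^\vartheta:=\chi e^{-\ii\vartheta\rho^*}\quad\text{in }L^2 .$$
We insert \eqref{loc} in \eqref{lower2} at $t=R^{-q}\vartheta_R$. One of the points $R\be_1\pm n$ stays in the ball of radius $M$, and the other tends to infinity. Letting $R\to\infty$ gives
$$c'\le\max_{|l'|\le M}\sum_l|(\chi^\vartheta)_l|\,\psi(l+l').$$
The coefficients $(\chi^\vartheta)_l$ are uniformly bounded. Each of them tends to $0$ as $\vartheta\to\infty$, by one integration by parts, since $\nabla\rho^*\ne0$ on the support of $\chi$. By dominated convergence the right side tends to $0$. This contradiction proves the claim.

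\emph{Step 3: conclusion.} Since $z$ was arbitrary and $d\ge2$, Step 2 shows that
$$\int|u|^2\cos x_2\,dx=0\qquad\text{for all }u\in\mathcal T .$$
Differentiate this identity in $\theta_n$ at $u=f(z)$. We find that $y=\ii u\cos x_2$ satisfies $\varpi(y,w^n(0))=0$ for all $n$. By \eqref{coord}, $y=\sum b_nw^n(0)$ with real $b_n$, and the series converges in $H^s$.

Consider the function
$$I(u)=\int\sin x_2\,\operatorname{Im}(\bar u\,\partial_{x_2}u)\,dx,\qquad\text{for which}\qquad dI(u)[y]=-\int|u|^2\sin^2x_2\,dx .$$
At a point where $I$ attains its maximum or minimum on the compact set $\mathcal T$, the differential $dI$ vanishes on every $w^n(0)$. It then vanishes on $y$, which forces $u=0$. So the maximum and the minimum both equal $I(0)=0$. Every point of $\mathcal T$ is therefore an extremum, and $\mathcal T=\{0\}$. This is impossible, because $\mathcal T$ is homeomorphic to $T_\xi$.\qed

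\end{document}
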